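\documentclass[11pt]{report}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{chapter}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{openproblem}{Open problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbf C}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sg}{sg}

\title{Tangent cones of minimal hypersurfaces at quadratic cylinders:\\ regularity, uniqueness and sharpness results}
\author{Claude}
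\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter*{Abstract}
We study the \emph{uniqueness of tangent cones} when the cone has nonisolated singularities. Let $C$ be any area-minimizing quadratic hypercone, for instance Simons' cone, and let $k\ge1$ be arbitrary. We prove that if $C\times\R^k$ is a multiplicity one tangent cone of a stationary integral varifold, at a point or at infinity, then it is the only one. For area-minimizing hypersurfaces this settles the uniqueness question, in every dimension, for all known models of the top-dimensional singular stratum. We also determine the rate of convergence at a point. It is a power of the radius, except for the two cones in $\R^8$, where it is $|\log\rho|^{-3}$. An example shows that this logarithmic rate is optimal for stationary varifolds.

\chapter*{Introduction}

\section*{Motivation and comments}

Solutions of Plateau's problem in codimension one are smooth outside a closed set of codimension seven, and our knowledge of this set comes from blow-up arguments. Among the open questions of the regularity theory, Caldini's thesis \cite[Open problem 1]{Cal} singles out the following:
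\begin{center}
{\it ``Does an area-minimizing current have exactly one tangent cone\\ at each interior point?''}
\end{center}
The answer is positive for two-dimensional currents \cite{Wh}, and when one tangent cone has multiplicity one and a smooth link \cite{AA,Si83}. There are also deep results at almost every singular point, see \cite{Si95} and, in higher codimension, \cite{DMS,KW}. Much less is known at a \emph{given} point whose tangent cone has nonisolated singularities.

The basic examples of such cones are the cylinders $C_{p,q}\times\R^k$ over the \emph{quadratic cones}
\[
C_{p,q}:=\{(u,v)\in\R^{p+1}\times\R^{q+1}:\ q|u|^2=p|v|^2\},\qquad p,q\ge1 .
\]
The cone $C_{p,q}$ is area-minimizing exactly when $p+q\ge7$ or $(p,q)\in\{(3,3),(2,4),(4,2)\}$, see \cite{BDG,Lawson,Lawlor}. The cones $C_{3,3}$ and $C_{2,4}$ are the only known singular minimizing hypercones in $\R^8$. Hence their cylinders are the only known models for singularities of codimension seven.

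Simon \cite{Si94} proved the uniqueness of $C\times\R$ for a class of cones containing $C_{p,q}$ with $p+q\ge7$. The two cones in $\R^8$ are excluded, because their cylinders carry the Jacobi field $y^3|x|^{-2}-y$. This field has degree one and does not come from a rotation. For area-minimizing hypersurfaces in $\R^9$, uniqueness was proved by Sz\'ekelyhidi \cite{Sz} for $C_{3,3}\times\R$, and by Firester, Tsiamis and Wang \cite{FTW} for $C_{2,4}\times\R$. Their proofs build comparison surfaces by gluing a smoothing of $C$ at each of the two singular points of the link. For $k\ge2$ the monomial $y^3$ is replaced by an arbitrary cubic form on $\R^k$. Such a form has zeros on the singular set of the link, possibly degenerate ones, and near these no general model is available for gluing. To our knowledge the problem was open for every $k\ge2$.

We solve it for all $k$, and without assuming minimality. Write $X=(x,y)$ with $y\in\R^k$. The exponent $\mu$ and the class of \emph{rigid} cones are defined in Section 1.1. Every $C_{p,q}$ with $p+q\ge7$ is rigid. We call $C_{3,3}$ and $C_{2,4}$ \emph{resonant}; for them $\mu=2$.

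\begin{main}[Uniqueness]\label{t:main}
Let $C$ be an area-minimizing quadratic cone, or any rigid cone. Let $k\ge1$ and $\CC:=C\times\R^k$. Let $V$ be a stationary integral varifold of codimension one which has $\CC$, with multiplicity one, as a tangent cone at $0$.
\begin{itemize}
\item[$i)$] $\CC$ is the unique tangent cone of $V$ at $0$. There are $K,\alpha>0$ such that, for $X\in\supp(V)$ near $0$,
\[
|x|^{\mu}\dist(x,C)\le K|X|^{1+\mu}\,\omega(|X|),\qquad
\omega(\rho):=\begin{cases}\rho^\alpha&\text{if $C$ is rigid},\\ |\log\rho|^{-3}&\text{if $C$ is resonant}.\end{cases}
\]
\item[$ii)$] Near $0$, the points where the density of $V$ is at least $\Theta(\CC,0)$ lie in a $k$-dimensional submanifold of class $\mathcal C^1$. At each of them the tangent cone is unique and is a rotation of $\CC$.
\end{itemize}
Likewise, if an entire stationary integral varifold has $\CC$, with multiplicity one, as a tangent cone at infinity, then it has no other.
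\end{main}

\begin{maincor}\label{c:main}
Let $T$ be an area-minimizing integral current of codimension one in an open subset of Euclidean space. If one tangent cone of $T$ at an interior point has support $C_{p,q}\times\R^k$, then the tangent cone at that point is unique.
\end{maincor}

The logarithm in Theorem \ref{t:main} really occurs.

\begin{main}[Sharpness]\label{t:sharp}
For every $k\ge2$ there is a stationary integral varifold $V$ in the unit ball of $\R^{8+k}$ whose tangent cone at $0$ is $C_{3,3}\times\R^k$, with multiplicity one, and such that for some $c>0$ and all small $\rho$
\[
\sup_{X\in\supp(V)\cap B_\rho}|x|^2\dist(x,C_{3,3})\ge c\,\rho^3|\log\rho|^{-3}.
\]
\end{main}

Several ideas come from earlier work. Measuring the distance from the cone with the Hardt--Simon foliation, and controlling it near the singular set with the maximum principle, goes back to \cite{Si94,Sz,ESp,ESz}. In particular, Edelen and Sz\'ekelyhidi \cite{ESz} prove a nonconcentration estimate on $C\times\R^k$ which is closely related to our Proposition \ref{p:lin}. Sz\'ekelyhidi \cite{Sz} discovered, for $k=1$, that the cubic Jacobi field is obstructed at order $4/3$ by the second coefficient in the expansion of the foliation. The passage from a \L ojasiewicz inequality to uniqueness is due to Simon \cite{Si83}. Deriving such an inequality from an explicit obstruction is in the spirit of \cite{CM}.

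The new point is that no comparison surface is needed. We show that, at the scale where it leaves the cone, the varifold itself converges to a leaf of the foliation. The obstruction can then be read off from Green's identity, and the zeros of the cubic form cause no difficulty. The uniqueness question for general cones remains open.

\section*{Guide to the paper}

\subsubsection*{Chapter 1: Preliminary results}
We recall the Hardt--Simon foliation and classify the Jacobi fields of degree one on the cylinder. For the resonant cones we determine the sign of the obstruction.

\subsubsection*{Chapter 2: Regularity results}
We prove that the linearization of a stationary varifold around $\CC$ is valid uniformly up to the spine, and we compute the obstruction.

\subsubsection*{Chapter 3: Uniqueness results}
We derive an inequality of \L ojasiewicz type and prove Theorem \ref{t:main} and Corollary \ref{c:main}.

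\subsubsection*{Chapter 4: Sharpness results}
We prove Theorem \ref{t:sharp} and list two open problems.

\chapter{Preliminary results}

This chapter collects what we need about the cone and the linearized equation. For the monotonicity formula, the constancy theorem, and Allard's compactness and regularity theorems we refer to \cite{SiBook}.

\section{Cones and foliations}

Let $C\subset\R^{n+1}$ be a nonflat area-minimizing hypercone with smooth (hence connected) link $\Gamma$ and unit normal $\nu$. We set
\[
N:=n+k,\qquad \CC:=C\times\R^k,\qquad r:=|x|,\qquad R:=|X|,\qquad \CC':=\CC\cap\{r>0\}.
\]
The \emph{spine} of $\CC$ is $\{r=0\}$. We identify hypersurfaces with multiplicity one varifolds. We denote by $V_\rho$ the image of a varifold $V$ under $X\mapsto X/\rho$. The letters $K$ and $c$ denote positive constants which depend only on $C$, $k$ and fixed auxiliary data, and may change from line to line.

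Let $\varphi>0$ satisfy $(\Delta_\Gamma+|A_\Gamma|^2)\varphi=\kappa\varphi$ on $\Gamma$, so that $\kappa>0$. The cone is \emph{strictly stable} if $\kappa<(n-2)^2/4$. In this case let $\mu$ be the smaller root of $\mu(n-2-\mu)=\kappa$, and set
\[
J_0:=r^{-\mu}\varphi,\qquad m:=n-2\mu>2.
\]
Then $LJ_0=0$, where $L:=\Delta_{\CC}+|A_{\CC}|^2$ is the Jacobi operator.

Hardt and Simon \cite{HS} proved that each side of $C$ contains a smooth connected area-minimizing hypersurface $H_\pm$, unique up to dilations. It meets each ray on that side once, transversally. A strictly stable cone is \emph{strictly minimizing} if and only if, after dilations, $H_\pm$ is outside a compact set the normal graph over $C$ of a function $\pm(1+o(1))J_0$, see \cite[Section 3]{HS}. From now on $C$ has both properties.

Put $H_0:=C$ and $H_a:=|a|^{1/(1+\mu)}H_\pm$ for $\pm a>0$. Define $\tau(x,y):=a$ when $x\in H_a$. The function $\tau$ is continuous and homogeneous of degree $1+\mu$. The asymptotics of $H_\pm$ give
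\begin{equation}\label{e:tau}
c\,r^\mu\dist(x,C)\le|\tau(X)|\le K r^\mu\dist(x,C),
\end{equation}
and, for $X\in\CC'$,
\begin{equation}\label{e:tau2}
\tau(X+w\nu)=(1+o(1))\,\frac{w}{J_0(X)}\qquad\text{as }\frac wr\to0 .
\end{equation}

\begin{definition}
A strictly stable and strictly minimizing cone $C$ is \emph{rigid} if every homogeneous Jacobi field on $C$ of integer degree in $[-\mu,1]$ is generated by a translation or a rotation.
\end{definition}

\begin{remark}\label{r:quadratic}
The minimizing quadratic cones are strictly stable and strictly minimizing, see \cite{HS,Lawlor} and the discussion in \cite{ESp}. For them $n=p+q+1$ and $\kappa=n-1$, and we take $\varphi\equiv1$. The eigenvalues of $-\Delta_\Gamma$ are
\[
(n-1)\Big(\frac{i(i+p-1)}p+\frac{j(j+q-1)}q\Big),\qquad i,j\ge0,
\]
and a Jacobi field of degree $\gamma$ corresponds to the eigenvalue $\gamma(\gamma+n-2)+n-1$. So the only degrees in $[-\mu,1]$ are $-\mu$, $0$ and $1$. They correspond to $J_0$, to the translations and to the rotations. If $n\ge8$, then $1<\mu<2$ and the cone is rigid. If $n=7$, then $\mu=2$ and $m=3$.
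\end{remark}

\begin{proposition}[Maximum principle]\label{p:max}
Let $V$ be a stationary integral $N$-varifold in $\R^{N+1}$. If the restriction of $\tau$ to $\supp(V)$ attains a global maximum or minimum $a$, then $H_a\times\R^k\subset\supp(V)$.
\end{proposition}

\begin{proof}
By \cite{Ilm}, two stationary integral $N$-varifolds in $\R^{N+1}$ whose supports meet in an $\mathcal H^{N-2}$-null set have disjoint supports. Hence $\supp(V)$ touches $H_a\times\R^k$ at a regular point of the latter. By \cite{SW}, if the support of a stationary varifold touches a connected smooth minimal hypersurface from one side, then it contains that hypersurface.
\end{proof}

\section{Jacobi fields on the cylinder}

It is convenient to divide by $J_0$. We set
\[
\LL h:=J_0^{-1}L(J_0h)=h_{rr}+\frac{m-1}{r}h_r+\frac{\operatorname{div}_\Gamma(\varphi^2\nabla_\Gamma h)}{r^2\varphi^2}+\Delta_yh .
\]
Let $\hat h(r,y)$ be the average of $h$ over $\Gamma$ with weight $\varphi^2$. Averaging commutes with $\LL$. We fix $s:=\min\{1,(m-2)/2\}$, so that
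\begin{equation}\label{e:super}
\LL r^{-s}=-s(m-2-s)\,r^{-s-2}<0 .
\end{equation}
If $C$ is resonant and $P$ is a homogeneous cubic polynomial on $\R^k$, then
\[
J_P:=r^{-2}P(y)-\tfrac16\Delta P(y)
\]
is a Jacobi field of degree one on $\CC'$.

\begin{lemma}\label{l:linear}
Let $h$ be a bounded solution of $\LL h=0$ in $\CC'\cap B_1$.
\begin{itemize}
\item[$i)$] $\hat h$ extends continuously to $r=0$. We call $h_0(y):=\hat h(0,y)$ the \emph{trace} of $h$.
\item[$ii)$] If $h$ is a bounded solution on all of $\CC'$, then it is constant.
\item[$iii)$] Suppose that $w=J_0h$ is homogeneous of degree one. If $C$ is rigid, then $w=\Omega X\cdot\nu$ with $\Omega$ antisymmetric. If $C$ is resonant, then $w=\Omega X\cdot\nu+J_P$ and $h_0=P$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{e:super}, the spine can be ignored when the maximum principle is applied to bounded functions: subtract $\delta r^{-s}$ and let $\delta\to0$.

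We claim that $|\nabla_yh|\le K_\rho\sup|h|$ in $\CC'\cap B_\rho$ for each $\rho<1$. Let $|h|\le1$ and $|\bar y|\le\rho$, and write $y-\bar y=(z,z')\in\R\times\R^{k-1}$. Let $g$ be the difference between $h$ and its reflection in $\{z=0\}$. On a small box $\{r<\ell,\ |z'|<\ell,\ 0<z<\ell\}$ the maximum principle gives
\[
|g|\le 2\ell^{-2}(r^2+|z'|^2)+K_\ell\, z(2\ell-z).
\]
Hence $|g|\le K_\ell|\bar x|$ on the ball of radius $|\bar x|/2$ centered at $(\bar x,\bar y)\in\CC'$, if $|\bar x|$ is small. The interior gradient estimate on this ball bounds $\partial_zg(\bar x,\bar y)=2\partial_zh(\bar x,\bar y)$. Away from the spine the claim is the usual interior estimate. By iteration, all $y$-derivatives of $h$ are bounded in $\CC'\cap B_\rho$.

It follows that $(r^{m-1}\hat h_r)_r=O(r^{m-1})$. Since $\hat h$ is bounded, we get $\hat h_r=O(r)$, which proves $i)$.

In $ii)$, scaling the claim shows that $h$ does not depend on $y$. Each coefficient of its eigenfunction expansion on $\Gamma$ is a combination of two powers of $r$. The exponent $0$ occurs only for the constant eigenfunction, so $h$ is constant.

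In $iii)$, the function $\partial_y^\beta h$ is bounded near $0$ and has degree $1+\mu-|\beta|$. So it vanishes when $|\beta|>1+\mu$. Thus $w=\sum_\beta y^\beta w_\beta(x)$, where $w_\beta$ is homogeneous of integer degree $1-|\beta|\in[-\mu,1]$. The coefficients with maximal $|\beta|$ are Jacobi fields on $C$. If $C$ is rigid, this forces $|\beta|\le1$. If $C$ is resonant, Remark \ref{r:quadratic} gives the same after subtracting some $J_P$. Then $\Delta_yw=0$, so all the $w_\beta$ are Jacobi fields, and $w=\Omega X\cdot\nu$. This field is bounded near the spine, so it does not contribute to the trace.
\end{proof}

\section{The second coefficient of the foliation}

In this section $p+q=6$ and $p\in\{2,3,4\}$. By uniqueness, $H_\pm$ is invariant under $O(p+1)\times O(q+1)$. Its graph function depends only on $r$ and solves $w''+6w'/r+6w/r^2=O(r^{-7})$. By variation of constants it equals $\pm(r^{-2}+b_\pm r^{-3}+O(r^{-5}))$, and this expansion can be differentiated. Hence, for $|a|\le1$ and large $r$, the graph function of $H_a$ is
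\begin{equation}\label{e:leaf}
w_a=a\,r^{-2}+B(a)\,r^{-3}+O(r^{-5}),\qquad B(a):=\pm b_\pm|a|^{4/3}\quad\text{for }\pm a\ge0 .
\end{equation}
These coefficients also govern the case $k=1$, see \cite{Sz,FTW}. We give a direct proof of the fact we need.

\begin{lemma}\label{l:b}
For both resonant cones, $b_++b_-<0$.
\end{lemma}

\begin{proof}
\emph{Reduction to a first order equation.} Let $H_+$ be the leaf in $\{p|v|^2>q|u|^2\}$. Near $u=0$ it has the form $|v|=f(\varrho)$ with $\varrho=|u|$, where $f$ is even and analytic and
\[
f''=(1+f'^2)\Big(\frac qf-\frac{pf'}\varrho\Big).
\]
The quantity $\varrho^pf'/\sqrt{1+f'^2}$ increases, so $f'>0$. Transversality to the rays gives $\varrho f'<f$. So this description is valid for all $\varrho$. Put
\[
z:=\frac{q\varrho^2}{pf^2},\qquad Y:=\frac{q\varrho}{pff'} .
\]
Then $Y>z$ and $\varrho z_\varrho=2z(Y-z)/Y$, so $z$ increases from $0$ to $1$. As a function of $z$, the quantity $Y$ is smooth at $z=0$ and satisfies
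\[
2z(Y-z)Y_z=Y(Y-z)-(pY^2+qz)(Y-1),\qquad Y(0)=1+\tfrac1p .
\]
Write $t:=1-z$ and $Y=1+\frac t2+\delta(t)$. Then $\delta(1)=\frac1p-\frac12$ and $3t+2\delta>0$, and the equation becomes
\begin{equation}\label{e:ode}
z(3t+2\delta)\delta_t=\Big(4-t+\frac32t^2\Big)\delta-\frac{zt^2}4+(3+3t+2\delta)\delta^2+(p-2)(Y^2-z)(Y-1).
\end{equation}

Let $\vartheta:=12/\sqrt{pq}$. From \eqref{e:leaf} we get $t=\vartheta(r^{-3}+b_+r^{-4})+O(r^{-6})$ and
\[
\delta=Y-z-\tfrac32t=-\tfrac12(\varrho t_\varrho+3t)+O(r^{-6})=\tfrac12\vartheta\, b_+r^{-4}+O(r^{-6}).
\]
So $b_+=2\vartheta^{1/3}\ell_p$, where $\ell_p:=\lim_{t\to0}t^{-4/3}\delta(t)$. Exchanging $p$ and $q$ gives $b_-=2\vartheta^{1/3}\ell_q$. It therefore suffices to prove
\[
\ell_2\le\tfrac18,\qquad \ell_3\le-\tfrac1{20},\qquad \ell_4\le-\tfrac2{15}.
\]

\emph{Barriers.} Let $\xi:=t^{1/3}$ and $\bar\delta:=\gamma\,\xi^4(1+\beta\xi)$, where
\[
(\gamma,\beta):=\big(\tfrac18,-1\big),\ \big(-\tfrac1{20},\tfrac12\big),\ \big(-\tfrac2{15},\tfrac12\big)\qquad\text{for }p=2,3,4 .
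\]
We show that $\delta<\bar\delta$ on $(0,1)$. For $p=3,4$ we have $\delta(1)<\bar\delta(1)$. For $p=2$, equation \eqref{e:ode} gives $\delta=z/30+O(z^2)$, while $\bar\delta=z/24+O(z^2)$. So the inequality holds for $t$ close to $1$. At the largest $t<1$ with $\delta=\bar\delta$ we would have $\delta_t\le\bar\delta_t$. Hence it is enough to check that, when $\bar\delta$ is inserted in \eqref{e:ode}, the left side is strictly smaller than the right side.

We have $3t\bar\delta_t=4\bar\delta+\gamma\beta\xi^5$, and the term containing $\bar\delta^2$ on the right side is nonnegative. With $\bar Y:=1+\frac t2+\bar\delta$, it remains to check that
\begin{equation}\label{e:barrier}
z\xi^5\Big(\tfrac23\gamma^2(1+\beta\xi)(4+5\beta\xi)+\gamma\beta+\tfrac\xi4\Big)<\Big(3t+\tfrac32t^2\Big)\bar\delta+(p-2)(\bar Y^2-z)(\bar Y-1).
\end{equation}
For $p=2$, after division by $\xi^5(1-\xi)/8$ this reads
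\[
\tfrac1{12}z(4-5\xi)<(1-\xi)(1+2\xi^2)+\tfrac32\xi^5 .
\]
It holds because the left side is at most $(1-\xi)/3$.

For $p=3,4$ we have $\frac83\gamma^2+\gamma\beta\le0$. So the left side of \eqref{e:barrier} is at most $zt^2(4\gamma^2+\frac14)\le zt^2/3$. Let $d:=-\bar\delta/t$, so that $0<d\le\frac32|\gamma|\le\frac15$. Then $\bar Y-1=t(\frac12-d)$ and $\bar Y^2-z\ge2t(1-d)$. Since $\frac z3+\frac32dt\le\frac13$, inequality \eqref{e:barrier} follows from
\[
\tfrac13+3d<(p-2)(1-d)(1-2d).
\]
For $p=3$ and $d\le\frac3{40}$ the left side is below $0.56$ and the right side is above $0.78$. For $p=4$ and $d\le\frac15$ the left side is at most $\frac{14}{15}$ and the right side is at least $\frac{24}{25}$.
\end{proof}

\chapter{Regularity results}

We now describe a stationary varifold on whose support $|\tau|\le\eps$. In Section 2.1 we show that it is a graph over $\CC$ outside a tube of radius comparable to
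\[
\lambda:=\eps^{1/(1+\mu)} .
\]
In Section 2.2 we identify it inside the tube. In Section 2.3 we compute the effect of the tube on the cubic Jacobi fields.

\section{Graphical approximation}

\begin{definition}
We denote by $\MM$ the class of stationary integral $N$-varifolds $V$ in $B_1$ with $\|V\|(B_1)\le\frac32\|\CC\|(B_1)$ and $\supp(V)\cap B_{1/2}\neq\emptyset$. We set
\[
e(V):=\sup_{\supp(V)\cap B_1}|\tau|,\qquad E(V):=\min_{O\in SO(N+1)}e(OV).
\]
\end{definition}

Note that $e(V_\rho)\le\rho^{-1-\mu}e(V)$ for $\rho\le1$, and similarly for $E$.

\begin{lemma}\label{l:graph}
For each $\rho<1$ there are $\eps_0,\Lambda_0,K>0$ with the following property. Let $V\in\MM$ and $e(V)\le\eps\le\eps_0$. Then there is a function $w$ on $\CC\cap B_\rho\cap\{r\ge\Lambda_0\lambda\}$ whose normal graph is a regular part of $V$ of multiplicity one. The rest of $\supp(V)\cap B_\rho$ lies in $\{r\le2\Lambda_0\lambda\}$. Moreover
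\begin{equation}\label{e:graph}
|w|+r|\nabla w|+r^2|\nabla^2w|\le K\eps r^{-\mu},\qquad |Lw|\le K\eps^2r^{-2\mu-3},
\end{equation}
and, with $X^\perp$ the normal part of the position vector at the corresponding point of the graph,
\begin{equation}\label{e:radial}
|w-R\,\partial_Rw|\le2|X^\perp| .
\end{equation}
\end{lemma}

\begin{proof}
Let $V_i\in\MM$ with $e(V_i)\le\eps_i\to0$. Any limit is nonzero and supported in $\CC$. By the constancy theorem and the mass bound it equals $\CC$.

Let $|y_i|\le\rho$ and $\rho_i\to0$ with $\rho_i/\lambda_i\to\infty$, and rescale $V_i$ by $X\mapsto(X-(0,y_i))/\rho_i$. By homogeneity of $\tau$, any limit is supported in $\CC$. By monotonicity its mass ratios are at most $\Theta(\CC,0)$. So it is either $0$ or $\CC$. Consider the mass ratio at $(0,y_i)$, computed with a smooth cutoff. It is continuous in the radius, and at each fixed small radius it tends to the value for $\CC$. If the limit were $0$, we could choose larger radii, still tending to zero, at which the ratio is half of that value. This is impossible, so the limit is always $\CC$.

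Allard's theorem now gives the graphical description, with small slope. The bound on $|w|$ comes from \eqref{e:tau}, and the derivative bounds from Schauder estimates. The minimal surface equation gives $|Lw|\le Kr^{-3}(|w|+r|\nabla w|+r^2|\nabla^2w|)^2$.

Finally, $\nu$ is constant along rays, so $X+R\,\partial_Rw\,\nu$ is tangent to the graph at $X+w\nu$. Hence $X+w\nu$ and $(w-R\,\partial_Rw)\nu$ have the same normal part. This gives \eqref{e:radial}.
\end{proof}

\section{Linearization up to the spine}

Let $V_i\in\MM$ and $e(V_i)\le\eps_i\to0$, with $\eps_i>0$. By Lemma \ref{l:graph} and \eqref{e:tau2}, a subsequence of $h_i:=w_i/(\eps_iJ_0)$ converges in $\mathcal C^1_{loc}(\CC'\cap B_1)$ to a solution of $\LL h=0$ with $|h|\le1$. We then call $(V_i,\eps_i)$ a \emph{blow-up sequence} with limit $h$. On the spine we set $h(0,y):=h_0(y)$.

\begin{proposition}\label{p:lin}
Let $(V_i,\eps_i)$ be a blow-up sequence with limit $h$.
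\begin{itemize}
\item[$i)$] If $X_i\in\supp(V_i)$ and $X_i\to X\in B_1$, then $\tau(X_i)/\eps_i\to h(X)$.
\item[$ii)$] If $y_i\to\bar y$ and $|\bar y|<1$, then the images of $V_i$ under $X\mapsto(X-(0,y_i))/\lambda_i$ converge to $H_a\times\R^k$, where $a=h_0(\bar y)$.
\end{itemize}
\end{proposition}

\begin{proof}
If $X\in\CC'$, then $i)$ follows from \eqref{e:tau2}. So fix $y_i\to\bar y$ and let $a:=h_0(\bar y)$.

\emph{Step 1: intermediate scales.} Let $x_i\in C$, and suppose that $r_i:=|x_i|\to0$ and $r_i/\lambda_i\to\infty$. We claim that $h_i(x_i,y_i)\to a$.

Fix a small $\ell$ and put $d:=|y-y_i|$. On the domain $\{\Lambda_0\lambda_i<r<\ell,\ d<\ell\}$ the function $g_i:=\hat h_i-\hat h$ satisfies, by \eqref{e:graph},
\[
|g_i|\le K,\qquad|\LL g_i|\le K(\lambda_i/r)^{1+\mu}r^{-2}.
\]
By \eqref{e:super} we have $\LL(d^4r^{-s})=-c\,d^4r^{-s-2}+4(k+2)d^2r^{-s}$. This is positive only where $d\le Kr$, so it is bounded above. Hence
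\[
\Phi:=d^4r^{-s}+K_1(2-d^2)
\]
satisfies $\Phi\ge1$ and $\LL\Phi\le0$ for a large constant $K_1$. We claim that, for a fixed large $K_2$, every $\delta>0$ and all large $i$,
\begin{equation}\label{e:compare}
|g_i|\le K_2(\lambda_i/r)^s+\delta\Phi .
\end{equation}
The first term absorbs $\LL g_i$, by \eqref{e:super}, and it dominates $|g_i|$ on $\{r=\Lambda_0\lambda_i\}$. On $\{d=\ell\}$ the second term dominates $|g_i|$ when $r$ is below a number depending only on $\delta$ and $\ell$. On the rest of the boundary $g_i\to0$ uniformly. So \eqref{e:compare} follows from the maximum principle. Evaluating it at $(r_i,y_i)$ and using Lemma \ref{l:linear}~$i)$, we get $\hat h_i(r_i,y_i)\to a$.

By \eqref{e:graph}, the functions $h_i(r_ix,y_i+r_iy)$ converge along subsequences to bounded solutions on all of $\CC'$. By Lemma \ref{l:linear}~$ii)$ these are constant, and the constant must be $a$. This proves the claim.

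\emph{Step 2: the scale $\lambda_i$.} Let $W$ be a subsequential limit of the varifolds in $ii)$. It is a stationary integral varifold in $\R^{N+1}$ with bounded mass ratios, and $|\tau|\le1$ on its support. For large $r$ it is a multiplicity one graph over $\CC$. Step 1 holds for all sequences $(x_i,y_i)$ as above. Together with \eqref{e:tau2} and a diagonal argument, it gives
\begin{equation}\label{e:far}
\sup\{|\tau(X)-a|:\ X\in\supp(W),\ r\ge\Lambda\}\to0\qquad\text{as }\Lambda\to\infty .
\end{equation}
Suppose that $a^*:=\sup_{\supp(W)}\tau>a$. By \eqref{e:far}, $r$ is bounded along a maximizing sequence. Translating in $y$ and passing to a limit, we find a stationary integral varifold which satisfies \eqref{e:far} and on whose support $\tau$ attains the maximum $a^*$. By Proposition \ref{p:max} its support contains $H_{a^*}\times\R^k$, which contradicts \eqref{e:far}.

The infimum is treated in the same way, so $\supp(W)\subset H_a\times\R^k$. The constancy theorem gives $ii)$.

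Finally let $X_i\to(0,\bar y)$. Along a subsequence, $|x_i|/\lambda_i$ either diverges or stays bounded. In the first case $i)$ follows from Step 1. In the second it follows from $ii)$ and the local Hausdorff convergence of supports.
\end{proof}

\section{The obstruction}

In this section $C$ is resonant, so that $\lambda^3=\eps$. We apply Lemma \ref{l:graph} with $\rho=3/4$. For $Z$ supported in $B_{1/2}$ with $|Z|\le Kr^{-2}$, put
\[
\langle w,Z\rangle:=\int_{\CC\cap\{r>\Lambda_0\lambda\}}wZ .
\]
For fixed $\Lambda$, the region $\{r\le\Lambda\lambda\}$ contributes at most
\begin{equation}\label{e:tube}
K\eps\int_0^{\Lambda\lambda}r^2\,dr=O(\eps^2).
\end{equation}
Let $\zeta=\zeta(R)$ be smooth, constant near $0$ and supported in $B_{1/4}$. Since $J_P$ is a Jacobi field of degree one,
\begin{equation}\label{e:LzJ}
L(\zeta J_P)=R^{-N-1}(R^{N+1}\zeta')'\,J_P .
\end{equation}

\begin{lemma}\label{l:obstruction}
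For a blow-up sequence with limit $h$ and every homogeneous cubic $P$,
\[
\lim_{i\to\infty}\eps_i^{-4/3}\langle w_i,L(\zeta J_P)\rangle=-\mathcal H^6(\Gamma)\int_{\R^k}\zeta(|y|)\,P(y)\,B(h_0(y))\,dy .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For large $\Lambda$ put $\chi^\Lambda:=\chi(r/\Lambda)$ and $\chi_i:=\chi(r/(\Lambda\lambda_i))$. By Green's identity and \eqref{e:graph},
\begin{equation}\label{e:green}
\Big|\int_{\CC} w_i\,L(\chi_i\zeta J_P)\Big|\le K\eps_i^2\int_{\Lambda\lambda_i}^1r^{-7}r^{-2}r^6\,dr\le K\Lambda^{-2}\eps_i^{4/3}.
\end{equation}
We have $\zeta J_P=\zeta(|y|)P(y)r^{-2}+O(1)$, and the $r$-derivative of the error is $O(r^{-1})$. Therefore
\[
L(\chi_i\zeta J_P)=\chi_iL(\zeta J_P)+\zeta(|y|)P(y)\,L(\chi_ir^{-2})+Z_i,
\]
where $|Z_i|\le Kr^{-2}$ and $Z_i$ is supported in $\{\Lambda\lambda_i\le r\le2\Lambda\lambda_i\}$. Integrate against $w_i$. By \eqref{e:tube}, the first and third terms give $\langle w_i,L(\zeta J_P)\rangle+O(\eps_i^2)$. After the substitution $x\mapsto\lambda_ix$, the second gives
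\[
\eps_i^{4/3}\int_{\R^k}\zeta(|y|)P(y)\int_C\lambda_i^{-1}w_i(\lambda_ix,y)\,L(\chi^\Lambda r^{-2})\,d\mathcal H^7(x)\,dy .
\]
The integrand is bounded and supported in $\{\Lambda\le r\le2\Lambda\}$. By Proposition \ref{p:lin}~$ii)$, the inner integral converges to $\int_Cw_a\,L(\chi^\Lambda r^{-2})$ with $a=h_0(y)$. Integration by parts gives
\[
\int_0^\infty r^{-2}L(\chi^\Lambda r^{-2})\,r^6dr=0,\qquad \int_0^\infty r^{-3}L(\chi^\Lambda r^{-2})\,r^6dr=1 .
\]
So, by \eqref{e:leaf}, the limit of the inner integral is $\mathcal H^6(\Gamma)B(a)+O(\Lambda^{-2})$. We insert this in \eqref{e:green}, and let first $i\to\infty$ and then $\Lambda\to\infty$.
\end{proof}

\chapter{Uniqueness results}

In Section 3.1 we bound the distance of a varifold from the rotations of $\CC$ by its failure to be a cone. In Section 3.2 we combine this with the monotonicity formula and show that the curve of rescalings has finite length.

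\section{An inequality of \L ojasiewicz type}

Let $\Psi$ be smooth, with $\Psi'<0$ on $[0,\frac14)$ and $\Psi=0$ on $[\frac14,\infty)$. For varifolds in $B_1$ define
\begin{align*}
F(V)&:=\int\Psi(R^2)\,d\|V\|-\int\Psi(R^2)\,d\|\CC\|,\qquad v(V)^2:=-2\int\Psi'(R^2)\,|X^\perp|^2\,d\|V\|,\\
d(V,V')&:=\sup\Big\{\int\phi\,d\|V\|-\int\phi\,d\|V'\|:\ \phi\in\mathcal C^1_c(B_{1/4}),\ |\nabla\phi|\le1\Big\}.
\end{align*}
Both $F$ and $v$ are invariant under rotations. We put
\[
\sigma:=1\ \text{ if $C$ is rigid},\qquad\sigma:=\tfrac43\ \text{ if $C$ is resonant}.
\]

\begin{proposition}\label{p:loj}
There are $\eps_1,K>0$ such that the following hold for $V\in\MM$.
\begin{itemize}
\item[$i)$] If $E(V)\le\eps_1$, then $E(V_{1/2})\le\frac14E(V)+Kv(V)^{1/\sigma}$.
\item[$ii)$] If $e(V)\le\eps_1$, then $e(V_{1/2})\le\frac14e(V)+Kd(V,\CC)$.
\item[$iii)$] If $E(V)\le\eps_1$, then $|F(V)|\le K\big(E(V)v(V)+E(V)^{1+\sigma}\big)$.
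\end{itemize}
\end{proposition}

\begin{proof}
\emph{Proof of $i)$.} Otherwise, after rotations, there is a blow-up sequence with $\eps_i=e(V_i)=E(V_i)$ such that
\[
E((V_i)_{1/2})>\tfrac14\eps_i,\qquad v(V_i)=o(\eps_i^\sigma).
\]
Let $h$ be its limit and $w:=J_0h$. By \eqref{e:radial} we have $w=R\,\partial_Rw$ in $\CC'\cap B_{1/4}$, and by analyticity in $\CC'\cap B_1$. So Lemma \ref{l:linear}~$iii)$ applies.

Suppose that $C$ is resonant, so that $w=\Omega X\cdot\nu+J_P$ and $h_0=P$. Take $\zeta\ge0$ as in Section 2.3, with $\zeta(0)=1$, and let $\chi_i$ be as in the proof of Lemma \ref{l:obstruction}, with $\Lambda$ fixed. We use \eqref{e:tube} and \eqref{e:LzJ}, and integrate by parts along rays:
\[
\langle w_i,L(\zeta J_P)\rangle=-\int_{\CC}R\,\zeta'\,J_P\,\partial_R\Big(\frac{\chi_iw_i}R\Big)+O(\eps_i^2).
\]
The term where the derivative falls on $\chi_i$ is $O(\eps_i^2)$, by \eqref{e:tube}. The other is $O(v(V_i))$, by \eqref{e:radial} and because $J_P\in L^2(\CC\cap B_1)$. Hence the left side is $o(\eps_i^{4/3})$. Since $P$ is odd, Lemma \ref{l:obstruction} gives
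\[
0=\int\zeta\,P\,B(P)\,dy=\frac{b_++b_-}2\int\zeta\,|P|^{7/3}dy .
\]
By Lemma \ref{l:b} we conclude that $P=0$.

So in all cases $w=\Omega X\cdot\nu$. Let $V_i':=\exp(-\eps_i\Omega)V_i$. By \eqref{e:tau} we have $e(V_i')\le K\eps_i$, and $(V_i',K\eps_i)$ is a blow-up sequence with limit $0$. Proposition \ref{p:lin}~$i)$ gives $e((V_i')_{1/2})=o(\eps_i)$, a contradiction.

\emph{Proof of $ii)$.} Otherwise there is a blow-up sequence with $e((V_i)_{1/2})>\eps_i/4$ and $d(V_i,\CC)=o(\eps_i)$. In the definition of $d$, take the signed distance from $\CC$ times a smooth function compactly supported in a small neighborhood of a point of $\CC'\cap B_{1/4}$. This shows that $h=0$ in $\CC'\cap B_{1/4}$, hence everywhere. We again contradict Proposition \ref{p:lin}~$i)$.

\emph{Proof of $iii)$.} Rotate so that $\eps:=E(V)=e(V)$. If $\eps=0$, then $V=\CC$, so assume $\eps>0$. By monotonicity, the tube $\{r\le2\Lambda_0\lambda\}\cap B_{1/2}$ has mass at most $K\lambda^n$ for both $V$ and $\CC$. On the graph we have $|X+w\nu|^2=R^2+w^2$, and the area element is
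\[
1+\tfrac12\big(|\nabla w|^2-|A_{\CC}|^2w^2\big)+O\big((\lambda/r)^{3+3\mu}\big).
\]
All the following integrals are over $\CC\cap\{r>\Lambda_0\lambda\}$. We obtain
\[
F(V)=\int\Psi'w^2+\frac12\int\Psi\,\big(|\nabla w|^2-|A_{\CC}|^2w^2\big)+O(\mathcal E),\qquad \mathcal E:=\lambda^n+\int_\lambda^1\Big(\frac\lambda r\Big)^{3+3\mu}r^{n-1}dr .
\]
We integrate the gradient term by parts. By \eqref{e:graph}, the boundary term and the integral of $\Psi\,wLw$ are $O(\mathcal E)$. So is the error made in replacing $\Psi'(R^2)$ by $\Psi'(R^2+w^2)$. Thus
\[
F(V)=\int\Psi'(R^2+w^2)\,w\,(w-R\,\partial_Rw)+O(\mathcal E).
\]
Since $\int_{B_{1/2}} w^2\le K\eps^2$, the integral is at most $K\eps\,v(V)$ in absolute value, by \eqref{e:radial}. In general $n>2+2\mu$, so $\mathcal E\le K\eps^2$. In the resonant case $3+3\mu=9>n$, so $\mathcal E\le K\lambda^7=K\eps^{7/3}$.
\end{proof}

\begin{remark}\label{r:isolated}
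If $V$ is a cone, then $v(V)=0$ and $V_{1/2}=V$. So by $i)$ every stationary integral cone sufficiently close to $\CC$ is a rotation of $\CC$.
\end{remark}

\section{Proof of Theorem \ref{t:main}}

Write $V(t):=V_{\exp(-t)}$, and denote by $E(t)$, $F(t)$, $v(t)$ the corresponding quantities. Testing stationarity with the vector field $\phi X$ gives
\[
\frac d{dt}\int\phi\,d\|V(t)\|=\int\nabla\phi\cdot X^\perp\,d\|V(t)\| .
\]
As long as the mass ratios are bounded, it follows that
\begin{equation}\label{e:speed}
F'=-v^2,\qquad d(V(t_1),V(t_2))\le K\int_{t_1}^{t_2}v\,dt .
\end{equation}

Let $I$ be an interval on which $V(t)\in\MM$ and $E(t)\le\eps_1$. For a small constant $c_1>0$ set
\[
G(t):=F(t)+c_1\int_t^{t+\log2}E^{2\sigma},\qquad D:=v^2+E^{2\sigma}.
\]
By Proposition \ref{p:loj}~$i)$ we have $E(t+\log2)^{2\sigma}\le\frac12E(t)^{2\sigma}+Kv(t)^2$. Together with Proposition \ref{p:loj}~$iii)$, this gives
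\begin{equation}\label{e:G}
G'\le-cD,\qquad|G|\le KD^{\frac{1+\sigma}{2\sigma}}\qquad\text{a.e. on }I .
\end{equation}
So $v\le\sqrt D\le-KG'\,|G|^{-\sigma/(1+\sigma)}$ where $G\ne0$, and $D=0$ a.e. where $G=0$. For $t_1<t_2$ in $I$ we conclude that
\begin{equation}\label{e:length}
\int_{t_1}^{t_2}v\,dt\le K\Big(|G(t_1)|^{\frac1{1+\sigma}}+|G(t_2)|^{\frac1{1+\sigma}}\Big).
\end{equation}

We first prove a uniform version of the theorem.

\begin{theorem}\label{t:uniform}
There are $\delta_0,K,\alpha>0$ with the following property. Let $V\in\MM$ satisfy $d(V,\CC)\le\delta_0$ and $\Theta(V,0)\ge\Theta(\CC,0)$. Then there is a rotation $O$ such that
\[
d(OV_\rho,\CC)+e(OV_\rho)\le K\omega(\rho)\qquad\text{for }0<\rho\le\tfrac12 .
\]
\end{theorem}

\begin{proof}
By monotonicity, every $V(t)$ with $t\ge0$ satisfies the mass bound in the definition of $\MM$. By compactness there is $\delta>0$ such that
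\begin{equation}\label{e:delta}
d(V(t),\CC)\le\delta\quad\Longrightarrow\quad V(t+3)\in\MM\ \text{ and }\ e(V(t+3))\le\eps_1 .
\end{equation}
Let $t^*$ be the supremum of the times $t$ such that $d(V(\cdot),\CC)\le\delta$ on $[3,t]$. If $\delta_0$ is small, then $t^*>7$, and $d(V(6),\CC)$ and $G(6)$ are as small as we wish.

By \eqref{e:delta} we may take $I=[6,t^*)$. The assumption on the density gives $G\ge F\ge0$, and $G$ is nonincreasing on $I$. By \eqref{e:speed} and \eqref{e:length} we get $d(V(t),\CC)\le\delta/2$ on $I$. Hence $t^*=\infty$.

From \eqref{e:G} we have $G'\le-cG^{2\sigma/(1+\sigma)}$. So $G$ decays exponentially if $\sigma=1$, and $G\le Kt^{-7}$ if $\sigma=4/3$. Then \eqref{e:length} gives
\[
\int_t^\infty v\le K\omega(\exp(-t))
\]
for some $\alpha\in(0,1]$. By \eqref{e:speed} all tangent cones of $V$ at $0$ agree in $B_{1/4}$, so they coincide. Since $E^{2\sigma}$ is integrable, the tangent cone is $O^{-1}\CC$ for a rotation $O$. Moreover $d(OV_\rho,\CC)\le K\omega(\rho)$.

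By \eqref{e:delta} applied to $OV$, Proposition \ref{p:loj}~$ii)$ applies to $OV_\rho$ for all $\rho$ below a fixed constant. It gives $e(OV_{\rho/2})\le\frac14e(OV_\rho)+K\omega(\rho)$. Iterating this inequality yields the bound on $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
A suitable rescaling of $V$ satisfies the hypotheses of Theorem \ref{t:uniform}. So the tangent cone is unique, and we may take $O$ to be the identity. Together with \eqref{e:tau}, this proves $i)$.

Let $S$ be the closed set of points in $ii)$. At a fixed small radius, Theorem \ref{t:uniform} also applies around every $Z\in S$ close to $0$. So the tangent cone at $Z$ is a unique rotation of $\CC$, and the convergence is uniform in $Z$. Denote its spine by $\pi_Z$.

Let $Z_i\ne Z_i'$ be such points, with $\rho_i:=|Z_i-Z_i'|\to0$. Rescale $V$ by $\rho_i$ around $Z_i$. A subsequential limit is a rotation of $\CC$ with spine $\lim\pi_{Z_i}$. It is also a rotated and translated copy of $\CC$ with spine $\lim\big((Z_i'-Z_i)/\rho_i+\pi_{Z_i'}\big)$. The two spines coincide, so
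\[
\dist(Z_i'-Z_i,\pi_{Z_i})=o(\rho_i),\qquad|\pi_{Z_i}-\pi_{Z_i'}|\to0 .
\]
Hence, near $0$, the set $S$ is a graph over a closed subset of $\pi_0$ which satisfies the hypotheses of Whitney's $\mathcal C^1$ extension theorem. This proves $ii)$.

Finally, let $\CC$ be a tangent cone at infinity. The set of tangent cones at infinity is connected. By Remark \ref{r:isolated}, the rotations of $\CC$ form an open and closed subset of it. So $V(t)\in\MM$ for very negative $t$, and $E(t)$ and $G(t)$ tend to $0$ as $t\to-\infty$. By \eqref{e:length}, $v$ is integrable near $-\infty$, and \eqref{e:speed} gives uniqueness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Near the point, $T$ is a finite sum, without cancellation, of boundaries of perimeter-minimizing sets which pass through that point, see \cite[Sections 27 and 37]{SiBook}. Along a subsequence of the given radii, each of these converges to a nonzero minimizing boundary supported in $C_{p,q}\times\R^k$. Hence it has this cylinder as a multiplicity one tangent cone, and Theorem \ref{t:main} applies. The orientation of the limit is unique as well, because the set of tangent cones is connected.
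\end{proof}

\chapter{Sharpness results}

In this chapter we prove Theorem \ref{t:sharp}. We impose symmetries which exclude all Jacobi fields of degree less than one. Lemma \ref{l:obstruction} then becomes a recursion for the coefficient of a cubic Jacobi field.

\section{A recursion in a symmetric class}

Taking products with $\R^{k-2}$, we may assume $k=2$, so that $N=9$. Let $C=C_{3,3}$. By symmetry and Lemma \ref{l:b} we have $b_+=b_-<0$. Let
\[
P:=\operatorname{Re}(y_1+iy_2)^3,\qquad J:=J_P=r^{-2}P .
\]
Consider the twelve isometries $S$ of $\R^2$ with $P\circ S=\sg(S)P$, where $\sg(S)=\pm1$. Let $\mathcal G$ be the group of pairs $(A,S)$, where $A\in O(8)$ preserves the two factors $\R^4$ if $\sg(S)=1$ and exchanges them otherwise. We call a function $f$ \emph{equivariant} if $f\circ(A,S)=\sg(S)f$. Both $\tau$ and $P$ are equivariant.

Let $h$ be the limit of a $\mathcal G$-invariant blow-up sequence. It is equivariant and depends only on $(r,y)$. Since $m=3$, we may regard it as a harmonic function on the unit ball of $\R^3\times\R^2$, radial in the first factor. It vanishes on $\{P=0\}$. Hence its Taylor expansion at $0$ is a multiple of $P$ plus terms of degree at least four.

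Fix a smooth $\psi\ge0$ supported in $(\frac18,\frac14)$ with $\int\psi=1$. For $V\in\MM$ with $0<e(V)\le\eps_0$ define
\[
a(V):=c_0\,\big\langle w,\ R^{-10}\psi(R)\,J\big\rangle,\qquad c_0^{-1}:=\int_{\CC\cap\partial B_1}J^2 .
\]
By orthogonality of spherical harmonics in $\R^5$, along an invariant blow-up sequence $a(V_i)/\eps_i$ converges to the coefficient of $P$ in the expansion of $h$. We call $V$ \emph{$\eta$-cubic} if it is $\mathcal G$-invariant, $a(V)>0$, and
\[
|\tau-a(V)P|\le\eta\,a(V)\qquad\text{on }\supp(V)\cap B_1 .
\]

\begin{lemma}\label{l:recursion}
There are $\theta,\eta\in(0,\frac14)$ and $a_0,c,K>0$ with the following property. If $V$ is $\eta$-cubic and $a(V)\le a_0$, then $V_\theta$ is $\eta$-cubic and
\[
c\,a(V)^{4/3}\le a(V)-a(V_\theta)\le K\,a(V)^{4/3}.
\]
\end{lemma}

\begin{proof}
It suffices to prove the conclusion for large $i$ along a subsequence of any sequence of $\eta$-cubic varifolds with $a_i:=a(V_i)\to0$, with constants independent of the sequence. Take $\eps_i:=2a_i$ and let $h$ be the limit. Then $|2h-P|\le\eta$, and $2h-P$ vanishes to fourth order at $0$. So $|2h-P|\le K_1\eta R^4$ in $B_{1/2}$, with $K_1$ absolute.

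Fix $\theta<\frac14$ with $K_1\theta\le\frac12$. We have $(V_i)_\theta\in\MM$ for large $i$, and $a((V_i)_\theta)/a_i\to1$. By Proposition \ref{p:lin}~$i)$, the varifold $(V_i)_\theta$ is $\eta$-cubic for large $i$.

Define $\zeta$ by
\[
R^{10}\zeta'(R)=\int_R^{R/\theta}\psi,\qquad\zeta=0\ \text{ for }R\ge\tfrac14 .
\]
Then $\zeta\le0$, and $\zeta$ is a negative constant near $0$. By scaling, \eqref{e:tube} and \eqref{e:LzJ},
\[
a((V_i)_\theta)-a(V_i)=c_0\langle w_i,L(\zeta J)\rangle+O(\eps_i^2).
\]
By Lemma \ref{l:obstruction}, the quotient $(a(V_i)-a((V_i)_\theta))/\eps_i^{4/3}$ tends to $c_0\mathcal H^6(\Gamma)\int\zeta PB(h_0)$. For $h_0=P/2$ this number is positive, because $\zeta\le0$ and $b_\pm<0$. Since $|2h_0-P|\le\eta$, it lies between two fixed positive constants once $\eta$ is small.
\end{proof}

\section{Proof of Theorem \ref{t:sharp}}

\begin{lemma}\label{l:start}
For every $\eta>0$ there are $\eta$-cubic varifolds with $a(V)$ arbitrarily small.
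\end{lemma}

\begin{proof}
Let $U:=\{1<r<2,\ 1<|y|<2\}$. Let $g:=P(y)g_0(r,|y|)$, where $g_0\ge0$ is smooth, nonzero and compactly supported in $U$. For an integer $i\ge10$ and $\delta>0$, minimize
\[
\operatorname{Per}(Q;B_{2i})-\delta\int_Qg
\]
among the sets $Q$ which agree with $Q_0:=\{\tau<0\}$ outside $B_i$ and for which $\mathbf 1_Q-\frac12$ is equivariant. A minimizer exists by the direct method.

Its first variation is a $\mathcal G$-invariant linear functional on vector fields. It vanishes on invariant fields supported in $B_i$, so by averaging it vanishes on all fields supported in $B_i$. Thus the reduced boundary of $Q$ is a $\mathcal G$-invariant integral varifold $V$ in $B_i$ with scalar mean curvature $\delta g$. In particular it is stationary in $B_1$.

The sets $\{\tau<a\}$ minimize perimeter. By Proposition \ref{p:max}, $Q_0$ is the only minimizer among its compactly supported perturbations. So, as $\delta\to0$ with $i$ fixed, $Q\to Q_0$ in $L^1$ and $V\to\CC$ in $B_i$, with local Hausdorff convergence of supports. Hence
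\[
\beta:=\max\Big\{\delta,\ \sup_{\supp(V)\cap U}|\tau|\Big\}\to0 .
\]
For small $\delta$ the two sets $U\cap\{\pm\tau>\beta\}$ are connected and do not meet $\supp(V)$, so $Q=Q_0$ on them. Replace $Q$ by $(Q\cup\{\tau<-2\beta\})\cap\{\tau<2\beta\}$. This preserves the symmetry, does not change $Q$ in $U$, and does not increase the perimeter. So we may assume that $|\tau|\le2\beta$ on $\supp(V)$.

Now choose $\delta_i\to0$ so fast that $V_i\to\CC$ in $\R^{10}$ and $\beta_i\to0$. Along a subsequence, $\delta_i/\beta_i\to\gamma\in[0,1]$, and the graph functions divided by $\beta_i$ converge locally on $\CC'$ to $r^{-2}h$. The function $h$ is equivariant and satisfies
\[
|h|\le2,\qquad-\Delta h=\gamma\,r^2g\quad\text{in }\R^5 .
\]
By Liouville's theorem and equivariance, $h$ is the Newtonian potential of $\gamma r^2g$. If $\gamma=0$, then $h=0$, while the definition of $\beta_i$ would give $\sup_U|h|=1$. So $\gamma>0$.

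The coefficient of $P$ in the expansion of $h$ at $0$ is a positive multiple of $\gamma\int_{\R^5}r^2gP\,R^{-9}$, so it is positive. Fix $\rho$ small, depending on $\eta$ and $h$. By Proposition \ref{p:lin}~$i)$, the varifold $(V_i)_\rho$ is $\eta$-cubic for large $i$, and $a((V_i)_\rho)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Let $\theta,\eta,a_0$ be as in Lemma \ref{l:recursion}. By Lemma \ref{l:start} there is an $\eta$-cubic varifold $V$ with $a(V)\le a_0$. Every $V_{\theta^j}$ is then $\eta$-cubic. The numbers $a_j:=a(V_{\theta^j})$ satisfy
\[
c\,a_j^{4/3}\le a_j-a_{j+1}\le K\,a_j^{4/3}.
\]
So $a_j\to0$, and the increments of $a_j^{-1/3}$ lie between two positive constants. Hence $a_j$ is comparable to $j^{-3}$.

Since $e(V_{\theta^j})\le2a_j$, the varifolds $V_{\theta^j}$ converge to $\CC$. By Theorem \ref{t:main} this is the tangent cone. For large $j$ their supports contain points of $B_1$ where $P\ge\frac34$, so $e(V_{\theta^j})\ge a_j/2$. The theorem follows from \eqref{e:tau}.
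\end{proof}

\subsubsection*{Future research directions}

The varifold of Theorem \ref{t:sharp} is constructed by minimizing in a symmetric class, and we have not shown that it minimizes among all competitors.

\begin{openproblem}
Is the rate $|\log\rho|^{-3}$ attained by an area-minimizing hypersurface?
\end{openproblem}

A positive answer to the following classical question, together with Corollary \ref{c:main}, would give uniqueness at every point of a minimizing hypersurface where some tangent cone has a spine of codimension seven.

\begin{openproblem}
Are $C_{3,3}$ and $C_{2,4}$, up to rotations, the only singular area-minimizing hypercones in $\R^8$?
\end{openproblem}

\begin{thebibliography}{99}

\bibitem{AA} W. K. Allard and F. J. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981).

\bibitem{BDG} E. Bombieri, E. De Giorgi and E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969).

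\bibitem{Cal} G. Caldini, \emph{Well-posedness properties of geometric variational problems: existence, regularity and uniqueness results}, Master's thesis, 2022, arXiv:2212.11951.

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Uniqueness of blowups and \L ojasiewicz inequalities}, Ann. of Math. 182 (2015).

\bibitem{DMS} C. De Lellis, P. Minter and A. Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents III: frequency 1 flat singular points and $\mathcal H^{m-2}$-a.e. uniqueness of tangent cones}, preprint.

\bibitem{ESp} N. Edelen and L. Spolaor, \emph{Regularity of minimal surfaces near quadratic cones}, Ann. of Math. 198 (2023).

\bibitem{ESz} N. Edelen and G. Sz\'ekelyhidi, \emph{A Liouville-type theorem for cylindrical cones}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{FTW} B. Firester, R. Tsiamis and Y. Wang, \emph{Uniqueness of cylindrical tangent cones $C_{p,q}\times\R$}, preprint, 2025.

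\bibitem{HS} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985).

\bibitem{Ilm} T. Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations 4 (1996).

\bibitem{KW} B. Krummel and N. Wickramasekera, \emph{Analysis of singularities of area-minimizing currents}, Parts I--III, arXiv:2304.10653, arXiv:2304.10272, arXiv:2607.13356.

\bibitem{Lawlor} G. R. Lawlor, \emph{A sufficient criterion for a cone to be area-minimizing}, Mem. Amer. Math. Soc. 91 (1991), no. 446.

\bibitem{Lawson} H. B. Lawson, \emph{The equivariant Plateau problem and interior regularity}, Trans. Amer. Math. Soc. 173 (1972).

\bibitem{Si83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\bibitem{SiBook} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, Canberra, 1983.

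\bibitem{Si94} L. Simon, \emph{Uniqueness of some cylindrical tangent cones}, Comm. Anal. Geom. 2 (1994).

\bibitem{Si95} L. Simon, \emph{Rectifiability of the singular sets of multiplicity 1 minimal surfaces and energy minimizing maps}, Surveys in Differential Geometry II, International Press, 1995.

\bibitem{SW} B. Solomon and B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989).

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.

\bibitem{Wh} B. White, \emph{Tangent cones to two-dimensional area-minimizing integral currents are unique}, Duke Math. J. 50 (1983).

\end{thebibliography}

\end{document}
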